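\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\dd}{{\rm d}}
\newcommand{\dlog}{{\rm d}\log}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\renewcommand\theta{\vartheta}

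\title{The geometries of $\phi^4$ theory do not cancel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $c_2$-invariant attaches a geometry to each primitive graph of $\phi^4$ theory. From eight loops on, some of these geometries are not of Tate type. A physical quantity, however, is a renormalized sum over all graphs, and the geometries could cancel in this sum.

We prove that none of them cancels. For every $\ell\geq3$ the geometries of the primitive $\ell$ loop graphs are exactly the constituents of top Hodge filtration in the motivic $\ell$ loop coefficient of the minimally subtracted $\beta$-function. The same holds for the coefficients of $\epsilon^\ell$ in the Wilson--Fisher exponents $\nu$ and $\omega$ of the $O(n)$ model, $n\geq0$. For every $\ell\geq8$ these motivic coefficients are not mixed Tate, and they contain geometries whose dimension grows linearly with $\ell$. Under Grothendieck's period conjecture it follows that none of them can be expressed in terms of multiple polylogarithms at algebraic arguments.
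\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected graph with $N$ edges and $\ell=h_1(G)$ loops. With one variable $\alpha_e$ for each edge, its graph polynomial is
$$
\Psi_G=\sum_{T\ {\rm spanning\ tree}}\ \prod_{e\notin T}\alpha_e .
$$
We call $G$ a $\phi^4$ graph if no vertex has degree above four. It is primitive if $N=2\ell$ while every non-empty proper subgraph has more than twice as many edges as loops. In this case the period
\begin{equation}\label{period}
P(G)=\int_{\alpha>0}\frac{\dd\alpha_1\cdots\dd\alpha_{N-1}}{\Psi_G^2|_{\alpha_N=1}}
\end{equation}
converges. It is a positive real number.

The periods of small $\phi^4$ graphs are multiple zeta values \cite{BK,Scensus}. To look beyond the range in which the integrals can be done, O. Schnetz \cite{SFq} introduced the $c_2$-invariant: if $G$ has at least three vertices, the number of zeros of $\Psi_G$ in $\FF_q^N$ is divisible by $q^2$, and $c_2^{(q)}(G)$ is the quotient modulo $q$. F. Brown and Schnetz \cite{K3} found an eight loop graph whose $c_2$ comes from a K3 surface. Brown and D. Doryn \cite{BD} proved that the integrand of this graph is not of Tate type. The searches in \cite{BSmod,Sgeo} then produced thousands of different $c_2$-invariants. In \cite{Sgeo} they are regarded as the geometries which govern the numbers of the theory.

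All these results are about single graphs, and a single graph is not observable. The basic observables of $\phi^4$ theory are its critical exponents \cite{WF}. Consider the $O(n)$ symmetric model in $D=4-2\epsilon$ dimensions, where $n\geq0$ is rational. This includes self-avoiding walks ($n=0$) and the Ising model ($n=1$). In minimal subtraction the $\beta$-function and the anomalous dimension of the mass are
$$
\beta(g)=-2\epsilon g+\sum_{\ell\geq1}\beta_\ell\, g^{\ell+1},\qquad \gamma_m(g)=\sum_{\ell\geq1}\mu_\ell\, g^\ell .
$$
At the non-trivial zero $g_*(\epsilon)$ of $\beta$ one obtains the scheme independent series
\begin{equation}\label{exponents}
\nu=\frac1{2+\gamma_m(g_*)}=\sum_{\ell\geq0}\nu_\ell\,\epsilon^\ell,\qquad \omega=\beta'(g_*)=\sum_{\ell\geq1}\omega_\ell\,\epsilon^\ell .
\end{equation}
Their coefficients are sums over all Feynman graphs with their counterterms. We ask which of the geometries are still present in these sums.

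Numbers do disappear from such sums. The classical example is the $\beta$-function of quenched quantum electrodynamics, from which $\zeta(3)$ drops out at three loops (see \cite{BDK}). In $\phi^4$ theory the $\beta$-function is known to seven loops \cite{KP,S7}, one loop short of the first K3 surface. Schnetz expects non-polylogarithmic contributions at eight loops, and only from primitive graphs (Section 4 in \cite{S7}). To our knowledge there has been no proof, at any loop order, that such contributions survive. Positivity of (\ref{period}) alone does not suffice. A sum of positive periods can be simpler than its terms, and graphs with subdivergences, which inherit geometries from their subgraphs and quotients, contribute with both signs.

We answer the question at all loop orders. As usual in this subject \cite{Bcosmic,Bnotes}, we work with motivic periods. A motivic period $\xi$ has a motive $M(\xi)$ and Galois conjugates. The \emph{height} of a motive is the largest $k$ for which the step $F^k$ of its Hodge filtration is non-zero. For a multiple zeta value this is the weight. The integrals which define the counterterms have natural motivic lifts, and these give lifts $\beta_\ell^\mm,\nu_\ell^\mm,\omega_\ell^\mm$ (Definition \ref{deflift}).

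To each primitive graph $G$ with $\ell\geq3$ we attach a motive $T_G$, its \emph{geometry}. It is either zero, or simple of some weight $w$ with $h^{w,0}=1$, like the transcendental part of a Calabi--Yau variety of dimension $w$. We call $w$ the dimension of the geometry. The motive $T_G$ is the one which the $c_2$ counts: for the powers $q$ of all but finitely many primes,
\begin{equation}\label{c2trace}
c_2^{(q)}(G)\equiv-\tr({\rm Frob}_q\,|\,T_G)\mod q .
\end{equation}
We write $\kappa_G>0$ for the combinatorial factor of $G$ in the $O(n)$ model.

\begin{thm}\label{main}
Let $\ell\geq3$ and let $\xi$ be one of $\beta_\ell^\mm$, $\nu_\ell^\mm$, $\omega_\ell^\mm$. Then $M(\xi)$ has height $2\ell-3$. Its simple subquotients of this height are exactly the motives $T_G^\vee(3-2\ell)$, where $G$ runs through the primitive $\phi^4$ graphs with $\ell$ loops and $T_G\neq0$. For each such geometry $T$ the partial sum
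$$
\sum_{G:\ T_G\cong T}\kappa_G\,P^\mm(G)
$$
over the primitive $\ell$ loop $\phi^4$ graphs is a non-zero Galois conjugate of $\xi$.
\end{thm}

So a single critical exponent determines the full list of $\phi^4$ geometries, loop order by loop order. The theorem also proves a motivic form of the conjecture that primitive graphs supply the highest weight at each order (Section 5.1 in \cite{Pthesis}).

\begin{thm}\label{nontate}
Let $\ell\geq8$ and let $\xi$ be one of $\beta_\ell^\mm$, $\nu_\ell^\mm$, $\omega_\ell^\mm$. Then $M(\xi)$ has a non-zero Hodge number $h^{2\ell-3,\,2\ell-3-w}$ with $w\geq2\lfloor(\ell-2)/6\rfloor$. In particular, $\xi$ is not mixed Tate over any number field.
\end{thm}

Both theorems are unconditional. To pass from motivic periods to real numbers we need Grothendieck's period conjecture, which says that the period map is injective (Chapter 13 in \cite{HMS}).

\begin{cor}\label{numbers}
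Assume the period conjecture. For $\ell\geq8$ none of the numbers $\beta_\ell$, $\nu_\ell$, $\omega_\ell$ is a polynomial over $\overline\QQ$ in $\pi^{\pm1}$ and multiple polylogarithms at algebraic arguments. In particular, none of them is a combination of multiple zeta values.
\end{cor}

The proof has two parts. First we show that no graph other than a primitive one reaches the height $2\ell-3$. For the $c_2$ of graphs with subdivergences such a vanishing is due to Brown, Schnetz and K. Yeats \cite{BSY}. A counterterm, however, also involves higher orders in $\epsilon$, an infrared regulator and numerators, and the $c_2$ sees none of these. We control them with a regulator for which two integrations can be done exactly in $D$ dimensions. Then we show that a primitive period with non-zero geometry is represented by a de Rham class in the top step of the Hodge filtration. This allows the Galois group to separate the geometries without changing the periods which belong to them, and at that point positivity applies.

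Section \ref{sectmot} has the separation argument. In Section \ref{sectgeo} we define $T_G$ and prove (\ref{c2trace}). Sections \ref{sectdimreg} and \ref{sectct} construct the motivic counterterms. The exact integrations are in Section \ref{sectini}, and the proof of Theorem \ref{main} is in Section \ref{sectpf}. Section \ref{sectprod} provides the graphs which are needed for Theorem \ref{nontate}. We end with some open problems.

\section{Motivic periods}\label{sectmot}
A motive is a Nori motive over $\QQ$ with rational coefficients \cite{HMS}. Motives form a Tannakian category whose simple objects are pure. A \emph{constituent} of $M$ is a simple subquotient. We write $M_{\rm B}$ and $M_{\rm dR}$ for the Betti and de Rham realizations. The functors $M\mapsto F^kM:=F^kM_{\rm dR}$ are exact.

The ring $\sP$ of motivic periods consists of the matrix coefficients $[M,v,\sigma]$ with $v\in M_{\rm dR}$ and $\sigma\in M_{\rm B}^\vee$. It has the period map $\per:\sP\to\CC$. The motivic version of $2\pi{\rm i}$ is a matrix coefficient $\LL$ of $\QQ(-1)$.

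Let $\xi=[M,v,\sigma]$, and let $M'\subseteq M$ be the submotive generated by $v$, i.e.\ the smallest one with $v\in M'_{\rm dR}$. The Galois conjugates of $\xi$ are the periods $[M,v',\sigma]$ with $v'\in M'_{\rm dR}$. The motive $M(\xi)$ is the quotient of $M'$ by the largest submotive on which $\sigma$ vanishes. Both notions depend only on $\xi$ (Section 2 in \cite{Bnotes}).

\begin{defn}\label{defheight}
The height of a motive is $\hgt M=\sup\{k:F^kM\neq0\}$, and $\hgt\xi=\hgt M(\xi)$. A Laurent series $\sum_j\xi_j\epsilon^j\in\sP((\epsilon))$ has height $\leq k$ if $\hgt\xi_j\leq k+j$ for all $j$.

A geometry is a simple motive $T$ with $F^0T=T_{\rm dR}$ and $\dim\gr_F^0T=1$. We write $\sP_{T,k}$ for the $\QQ$-vector space of all $[M,v,\sigma]$ such that $v\in F^kM$ and every constituent of $M$ of height $\geq k$ is isomorphic to $T^\vee(-k)$.
\end{defn}

The height of a sum is at most the maximum of the heights, and the height of a product is at most their sum. The series $\epsilon$ has height $-1$. Elements of $\QQ[[\epsilon]]$ have height $\leq0$. Taking the polar part of a series does not raise its height.

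\begin{lem}[separation]\label{lemsep}
Let $\xi=\xi_0+\sum_T\xi_T$, where $\hgt\xi_0<k$, the sum is over finitely many non-isomorphic geometries, and $\xi_T\in\sP_{T,k}$. Then every $\xi_T$ is a Galois conjugate of $\xi$. The constituents of $M(\xi)$ of height $\geq k$ are exactly the motives $T^\vee(-k)$ with $\xi_T\neq0$.
\end{lem}
\begin{proof}
Omit the terms $\xi_T=0$. Write $\xi_T=[M_T,v_T,\sigma_T]$ as in Definition \ref{defheight} and $\xi_0=[M_0,v_0,\sigma_0]$ with $\hgt M_0<k$. Then $\xi=[M,v,\sigma]$ for the direct sum $M$ of these motives, so $M(\xi)$ has no other constituents of height $\geq k$.

Let $M'\subseteq M$ be generated by $v$. Fix $T$ and let $\pi:M\to M_T$ be the projection. The motive $Q=\pi(M')/(M'\cap M_T)$ is a subquotient of $M_T$. By Goursat's lemma it is also a subquotient of $\ker\pi$. These two motives have no common constituent of height $\geq k$, hence $F^kQ=0$. Because $v_T\in F^k\pi(M')$, we get $v_T\in M'_{\rm dR}$. So $\xi_T=[M,v_T,\sigma]$ is a conjugate of $\xi$, and $M(\xi_T)\subseteq M(\xi)$.

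As $\xi_T\neq0$, the image of $v_T$ in $F^kM(\xi_T)$ is non-zero. The motive $M(\xi_T)$ is a subquotient of $M_T$, so it has the constituent $T^\vee(-k)$.
\end{proof}

\section{The geometry of a graph}\label{sectgeo}
This section is a birational version of the cohomological denominator reduction of Brown and Doryn \cite{BD}.

Let $\theta$ be a rational $d$-form on an irreducible variety of dimension $d$ over $\QQ$. On a smooth dense open set $U$ where $\theta$ is regular, its class generates a submotive of $H^d(U)$. When $U$ shrinks, these submotives map onto each other, so they stabilize. We call the limit $M(\theta)$. It has height $\leq d$.

A form $\theta\neq0$ is \emph{logarithmic} if it has at most simple poles on every smooth birational model. By \cite{Del}, $F^dH^d(U)$ consists of zero and the logarithmic forms which are regular on $U$. A non-zero residue of a logarithmic form along a divisor is logarithmic.

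\begin{defn}
The form $\theta$ is negligible if $\hgt M(\theta)<d$. In this case we set $T(\theta)=0$.

The form $\theta$ is simple if it is logarithmic and spans $F^dM(\theta)$. In this case $M(\theta)$ has exactly one constituent $H$ of height $d$, and we define the geometry $T(\theta)=H^\vee(-d)$.

In both cases we say that $T(\theta)$ is defined.
\end{defn}

These notions are invariant under birational maps and under scaling by $\QQ^\times$. A form with a rational primitive is negligible, and $T(\dlog t)=\QQ(0)$.

\begin{lem}\label{lemforms}
\begin{enumerate}
\item If $T(\theta_1)$ and $T(\theta_2)$ are defined, then so is $T(\theta_1\wedge\theta_2)$ on the product variety. It vanishes if one of the two vanishes. Otherwise it is a constituent of $T(\theta_1)\otimes T(\theta_2)$. In particular, $T(\dlog t\wedge\theta_2)=T(\theta_2)$.
\item If $f\neq0$ is homogeneous of degree $d+1$ in $d+1$ variables, then $T(f):=T(\dd\alpha/f)$ is defined. It equals $T(\Omega/f)$, where $\Omega$ is the standard form on $\PP^d$.
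\item Set $T(0)=0$. If $f$ is as in {\rm(2)} and $f=(A_1\alpha_1+A_0)(B_1\alpha_1+B_0)$ with $A_i,B_i$ independent of $\alpha_1$, then $T(f)=T(A_1B_0-A_0B_1)$, provided that $d\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By the K\"unneth formula $M(\theta_1\wedge\theta_2)$ is a subquotient of $M(\theta_1)\otimes M(\theta_2)$. Moreover, a product of logarithmic forms is logarithmic.

(2) Let $U=\PP^d\setminus\{f=0\}$. A logarithmic form on $U$ has at most simple poles along $f=0$, so it is a constant multiple of $\Omega/f$. Hence $F^dH^d(U)$ is zero or spanned by $\Omega/f$, and $\Omega/f$ is negligible or simple accordingly. Now use $\dd\alpha/f=\pm\dlog\alpha_1\wedge\Omega/f$ and (1).

(3) If the resultant is non-zero, then
\begin{equation}\label{resultant}
\frac{\dd\alpha}{f}=\dlog\frac{A_1\alpha_1+A_0}{B_1\alpha_1+B_0}\wedge\frac{\dd\alpha_2\cdots\dd\alpha_{d+1}}{A_1B_0-A_0B_1},
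\end{equation}
and the argument of the logarithm can replace $\alpha_1$ as a birational coordinate. Otherwise the two factors of $f$ are proportional, and $1/f$ has a rational primitive in $\alpha_1$.
\end{proof}

Let $G$ be connected with $N=2\ell\geq6$ edges. We do not assume that $G$ is primitive. We recall some facts from \cite{Bper}, see also Sections 2 and 4 in \cite{Sgeo}. For two edges $1,2$ write $\Psi_G=A_{12}\alpha_1\alpha_2+A_1\alpha_1+A_2\alpha_2+A_0$. Then
\begin{equation}\label{dodgson}
A_1A_2-A_{12}A_0=(\Psi_G^{1,2})^2
\end{equation}
for a Dodgson polynomial $\Psi_G^{1,2}$ of degree $\leq1$ in each variable. The 3-invariant ${}^3\Psi_G(1,2,3)$ is the product of the two coefficients of $\Psi^{1,2}_G$ with respect to $\alpha_3$. It is zero or homogeneous of degree $N-3$ in $N-3$ variables. For any two further edges $4,5$, the reduction in Lemma \ref{lemforms} (3) can be applied to it with $\alpha_4$ and then with $\alpha_5$. The result is the 5-invariant. Up to sign, it does not depend on the order of the five edges. Therefore the following motive does not depend on the choice of the edges $1,2,3$.

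\begin{defn}
The geometry of $G$ is $T_G=T({}^3\Psi_G(1,2,3))$.
\end{defn}

We will mostly use the edges of a 3-valent vertex. Let $v$ be such a vertex in any connected graph $G$ without bridges. Let the edges $1,2,3$ join $v$ to the vertices $v_1,v_2,v_3$, which may coincide. The graph $H=G-v$ is connected, and we write $\alpha'$ for its variables. Let $f_0=\Psi_H$. For $\{i,j,k\}=\{1,2,3\}$ let $f_i$ be the sum of $\prod_{e\notin S}\alpha_e$ over the spanning forests $S$ of $H$ with two trees, one containing $v_i$ and the other containing $v_j$ and $v_k$. Set
$$
b_i=f_i/f_0,\qquad s_i=\alpha_i+b_i,\qquad E=s_1s_2+s_1s_3+s_2s_3 .
$$
By Example 32 in \cite{Bper} (Lemma 19 in \cite{Sgeo}, where the $f_i$ have the opposite sign),
\begin{equation}\label{star}
\Psi_G=f_0E,\qquad {}^3\Psi_G(j,k,i)=\pm f_0f_i .
\end{equation}
If the $\alpha_e$ are read as resistances, then $b_j+b_k$ is the effective resistance of $H$ between $v_j$ and $v_k$. So, seen from $v_1,v_2,v_3$, the network $H$ is a star with resistances $b_1,b_2,b_3$.

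\begin{ex}\label{exK4}
For the complete graph $K_4$ the product $f_0f_i$ has the form $(\alpha_4+\alpha_5+\alpha_6)\alpha_4\alpha_5$. Hence $T_{K_4}=\QQ(0)$.
\end{ex}

\begin{lem}\label{lemc2}
Let $G$ be primitive with $\ell\geq3$. If $T_G$ is non-zero of weight $w$, then it is a constituent of $H^w(Y)$ for a smooth projective variety $Y$ over $\QQ$. For all but finitely many primes $p$, the congruence (\ref{c2trace}) holds for all powers $q$ of $p$, where the trace is taken on the crystalline realization.
\end{lem}
\begin{proof}
Let $f$ be a 3-invariant. By \cite{K3} (Theorem 28 in \cite{Sgeo}), $-c_2^{(q)}(G)$ is the number of zeros of $f$ in $\FF_q^{N-3}$ modulo $q$. If $f=0$ we are done. Otherwise let $d=N-4$ and $U=\PP^d\setminus\{f=0\}$. Then $c_2^{(q)}(G)\equiv-|U(\FF_q)|\mod q$.

The space $\gr^0_FH^i_c(U)$ is dual to $F^dH^{2d-i}(U)$. This vanishes for $i>d$, and also for $i<d$ because $U$ is affine. By the proof of Lemma \ref{lemforms} (2), the only constituent of $H_c^*(U)$ with $\gr_F^0\neq0$ is therefore $T_G$, if it is non-zero. It occurs once, in the even degree $d$.

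Compactify $U$ with a simple normal crossing divisor. By the weight spectral sequence, each constituent of weight $w$ is a constituent of $H^w$ of a closed stratum. Let $p$ be a prime at which the compactification and all strata have good reduction. Then the constituents are crystalline at $p$. By inclusion-exclusion and the crystalline trace formula for the strata, $|U(\FF_q)|$ is the alternating sum of the Frobenius traces of the constituents. The filtered Frobenius module of each constituent is weakly admissible, and its filtration is the Hodge filtration (see \cite{DN} for the comparison on Nori motives). If $\gr^0_F=0$, all slopes are hence $\geq1$ and the trace is divisible by $q$.
\end{proof}

The next lemma is the counterpart for $T_G$ of Theorem 5 in \cite{BSY}.

\begin{lem}\label{lemsub}
Let $G$ be connected without bridges and with $N=2\ell\geq6$. If $G$ is not primitive, then $T_G=0$.
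\end{lem}
\begin{proof}
Suppose that $G$ has a 2-valent vertex. Then $\Psi_G$ depends on its two edges only through the sum of their variables. By (\ref{dodgson}) the same holds for the 3-invariant $f$ of any three other edges. So $f=0$, or $\dd\alpha/f$ is exact.

Now suppose that there is no 2-valent vertex. Let $\gamma$ be a minimal non-empty subgraph with $|\gamma|\leq2h$, where $|\gamma|$ is its number of edges and $h=h_1(\gamma)$. It is a proper subgraph. By minimality it is connected without bridges, and it is a self-loop or has $|\gamma|=2h$. In the second case $N-|\gamma|$ is even. It is not 2, because then $G/\gamma$ would be a double edge and $G$ would have a 2-valent vertex. So we can choose the edges $1,2,3$ outside $\gamma$.

Substitute $\alpha_e=\lambda y_e$ for $e\in\gamma$, with one $y_e$ equal to 1. The factorization property of graph polynomials \cite{BEK} gives $\Psi_G=\lambda^h(\Psi_\gamma(y)\Psi_{G/\gamma}+O(\lambda))$. By (\ref{dodgson}) the 3-invariant is $f=\lambda^{2h}(\Psi_\gamma(y)^2\tilde f+O(\lambda))$ for some polynomial $\tilde f$. We may assume $f\neq0$. Including the remaining variables in $y$, we get
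$$
\frac{\dd\alpha}f=\pm\frac{\lambda^{|\gamma|-2h-1}\,\dd\lambda\,\dd y}{\Psi_\gamma(y)^2\tilde f+O(\lambda)} .
$$
If $|\gamma|<2h$ or $\tilde f=0$, the pole at $\lambda=0$ is not simple. Otherwise $\Psi_\gamma(y)$ is not constant, and the residue at $\lambda=0$ has a multiple pole. So $\dd\alpha/f$ is not logarithmic. By Lemma \ref{lemforms} (2) it is negligible.
\end{proof}

\section{Dimensional regularization}\label{sectdimreg}
The Laurent coefficients of dimensionally regularized integrals are periods \cite{BB,BW}. We lift them to $\sP$ with the logarithm sheaf. This idea goes back to M. Marcolli \cite{Mar}; see also \cite{BDu} for integrals in one variable.

\begin{defn}
Let $\psi\neq0$ be a polynomial in $d$ variables with non-negative rational coefficients. A function $r\in\QQ(\alpha)$ is admissible if it has a denominator $r_0$ such that $\psi^k\leq Cr_0$ on $[0,1]^d$ for some positive integers $k$ and $C$. We call
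$$
I(r,\psi)=\int_{[0,1]^d}r\,\psi^\epsilon\,\dd\alpha
$$
a cube integral of dimension $d$ with form $\theta=r\,\dd\alpha$.
\end{defn}

The integral converges for large real part of $\epsilon$, and it is continued meromorphically. We extend it $\QQ(\epsilon)$-linearly in $r$. Admissible functions form a ring which contains $1/\psi$ and is closed under the derivatives $\partial_i=\partial/\partial\alpha_i$. They restrict to admissible functions on each facet of the cube on which $\psi$ does not vanish identically. On the other facets we define the integral to be zero.

A \emph{model} is a smooth quasi-projective variety $V$ with a birational morphism to $\Aff^d$ and a simple normal crossing divisor $\Delta$, all over $\QQ$, such that
\begin{enumerate}
\item $V\setminus\Delta$ is an open subset of $\{\psi\, r_0\prod_i\alpha_i(1-\alpha_i)\neq0\}\subset\Aff^d$,
\item the closure $\sigma$ of $[0,1]^d\cap(V\setminus\Delta)$ in $V(\RR)$ is compact,
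\item $r$ is regular where $\psi\neq0$.
\end{enumerate}
Models exist. One resolves singularities so that $\psi^k/r_0$ becomes a morphism to $\PP^1$, and one deletes the fiber over $\infty$. This fiber does not meet $\sigma$ because $\psi^k/r_0$ is bounded on the cube.

Let $A$ be a union of components of $\{\psi=0\}\subset V$ which contains the poles of $\theta$. Let $B$ be the union of the other components of $\Delta$. On $V\setminus\Delta$ let $\sL$ be the pull-back of the logarithm sheaf under $\psi$. It is a local system of free $\QQ[[x]]$-modules of rank one, with monodromy ${\rm e}^{-kx}$ along a loop on which $\psi$ winds $k$ times around zero. Its graded pieces are $x^j\sL/x^{j+1}\sL=\QQ(j)$. We write $\sL_!$ for its extension by zero to $V$, and we set
$$
M_m=H^d(V\setminus A,\ \sL_!/x^m),\qquad m\geq1 .
$$
These are motives, by the functoriality of motivic sheaves \cite{IM,Tub}. The de Rham realization of $M_m$ is computed by the complex
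\begin{equation}\label{complex}
\Omega^\bullet_{V\setminus A}(\log B)(-B)\otimes\QQ[\epsilon]/\epsilon^m,\qquad\nabla=\dd+\epsilon\,\dlog\psi ,
\end{equation}
and the comparison isomorphism sends $x$ to $2\pi{\rm i}\epsilon$. The form $\theta$ is a section of the top term of (\ref{complex}). So it defines compatible classes in all $M_m$.

The chain $\sigma$ with the real branch of $\log\psi$ is a $\QQ[[x]]$-linear functional on $H^d(V,\sL_!)$. The restriction map
\begin{equation}\label{restriction}
H^d(V,\sL_!)\longrightarrow H^d(V\setminus A,\sL_!)=\varprojlim M_{m,{\rm B}}
\end{equation}
becomes an isomorphism when $x$ is inverted. Indeed, near a point of $A$ the cohomology of the complement of $A$ has a K\"unneth factor from a punctured disk with monodromy ${\rm e}^{-kx}$, $k>0$, and this factor is annihilated by $x$. So $\sigma$ extends uniquely to a $\QQ[[x]]$-linear functional $\sum_j\sigma_jx^j$ on the right hand side of (\ref{restriction}) with values in $\QQ((x))$. Each $\sigma_j$ factors through $M_{m,{\rm B}}$ for large $m$. We define
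\begin{equation}\label{lift}
I^\mm(r,\psi)=\sum_j\LL^j\,[M_m,\theta,\sigma_j]\,\epsilon^j\in\sP((\epsilon)),
\end{equation}
where $m$ is taken large in each term. The same extension of $\sigma$, made for generic complex $\epsilon$, is the regularized twisted cycle which provides the meromorphic continuation of the integral \cite{AK}. Hence $\per I^\mm$ is the Laurent expansion of $I$.

The lift does not depend on the choices. Enlarging $A$ gives a restriction map which respects $\theta$ and $\sigma$. For $A=\{\psi=0\}$ the same holds for the pull-back along a morphism of models and for the map which forgets additional components of $\Delta$. Any two models are dominated by a third one. In particular, the lift is linear in $r$.

\begin{lem}\label{lemstokes}
\begin{enumerate}
\item Stokes' formula holds for the lifts: the lift of $\int\partial_i(r\psi^\epsilon)\,\dd\alpha$ is $I^\mm(r,\psi)|_{\alpha_i=1}-I^\mm(r,\psi)|_{\alpha_i=0}$, where the two terms are the lifted integrals over the facets.
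\item If $\int|\theta|$ converges, then $I^\mm$ has no pole. Its constant term is the motivic period $[H^d(V,\Delta),\theta,\sigma]$ for a suitable model.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $A=\{\psi=0\}$. Then $\sL$ extends to $V\setminus A$, and $M_m$ is a cohomology group relative to $B$. The form $\eta=\pm r\prod_{j\neq i}\dd\alpha_j$ is regular on $V\setminus A$. Multiplication by $\epsilon$ in (\ref{complex}) is the realization of the morphism $x:M_m(1)\to M_m$. So the lift in question is given by (\ref{lift}) with $\nabla\eta$ in place of $\theta$. The class of $\nabla\eta$ is the image of the restrictions of $\eta$ to the components of $B$ under the connecting morphism. The transpose of this morphism takes $\sigma$ to its boundary. The form $\eta$ restricts to zero on the components which are contracted in $\Aff^d$. The remaining components that carry a part of the boundary are models of the facets, and only $\alpha_i=0$ and $\alpha_i=1$ contribute.

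(2) In local coordinates adapted to $\Delta$ the set $\sigma$ is a union of orthants. By convergence, $\theta$ has no pole along a component of $\Delta$ which meets $\sigma$. Delete the other components from $V$ and take $A=\emptyset$. Then (\ref{restriction}) is the identity.
\end{proof}

\begin{ex}\label{exbubble}
Two applications of Stokes' formula give
$$
I^\mm\big((\alpha_1+\alpha_2)^{-2},\,\alpha_1+\alpha_2\big)=\frac{2-\exp(\epsilon\log^\mm2)}{\epsilon(1-\epsilon)} .
$$
This series has height 1 and polar part $1/\epsilon$.
\end{ex}

The top height of a cube integral is governed by its form alone. It depends neither on $\psi$ nor on the divergences.

\begin{lem}\label{lemheight}
Let $I$ be a cube integral of dimension $d$ with form $\theta$.
\begin{enumerate}
\item We have $\hgt I^\mm\leq d$.
\item If $\theta$ is negligible, then $\hgt I^\mm\leq d-1$.
\item If $\theta$ is simple, then the coefficient of $\epsilon^j$ in $I^\mm$ lies in $\sP_{T(\theta),\,d+j}$.
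\end{enumerate}
\end{lem}
\begin{proof}
Choose a smooth compactification $Y$ of $V\setminus A$ with boundary $A'$ such that $A'$ and the closure of $B$ together have simple normal crossings. Then $F^{d+1}M_1=0$ and $F^dM_1=H^0(Y,\Omega^d(A'))$. This space injects into $H^d(U)$ for every dense open $U\subseteq V\setminus\Delta$. The constituents of the kernel of $M_m\to M_1$ are constituents of the twists $M_1(j)$ with $j\geq1$. So the kernel of $M_m\to H^d(U)$ has height $<d$.

Let $M'\subseteq M_m$ be generated by $\theta$. For small $U$ its image in $H^d(U)$ is $M(\theta)$. Hence $M'$ and $M(\theta)$ have the same constituents of height $\geq d$. The coefficient of $\epsilon^j$ in (\ref{lift}) is a matrix coefficient of $M'(-j)$. This proves (1) and (2).

For (3) it remains to see that $\theta\in F^dM_m$. The Hodge filtration is induced by the extension $\Omega^\bullet_Y(\log(A'+B))(-B)\otimes\QQ[\epsilon]/\epsilon^m$ of (\ref{complex}), filtered by the degree of the form minus the exponent of $\epsilon$ \cite{Sai}. Because $\theta$ is logarithmic and regular on $V\setminus A$, it is a global section of $\Omega_Y^d(A')$, so it lies in $F^d$.
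\end{proof}

\section{Counterterms}\label{sectct}
We consider connected graphs without bridges and with $\ell\geq1$ loops in which every vertex is completed to degree four by external legs. Multiple edges and self-loops are allowed. A \emph{vertex graph} has four legs and $N=2\ell$ edges. A \emph{self-energy graph} has two legs and $N=2\ell-1$ edges. Legs are not counted in the valence of a vertex. The only vertex graph with one loop is the double edge, or bubble.

In minimal subtraction the counterterms are polynomials in the momenta and the squared mass \cite{BM}, and they can be computed with any infrared regulator \cite{Vla}. We use the propagator
\begin{equation}\label{propagator}
\int_0^1{\rm e}^{-\alpha k^2}\,\dd\alpha .
\end{equation}
To see that this is allowed, split the massive propagator $\int_0^\infty{\rm e}^{-\alpha(k^2+m^2)}\dd\alpha$ at $\alpha=1$. The part $\alpha\geq1$ is a Schwartz function of $k$. In a renormalized amplitude, collect the terms in which a given set of edges carries this part. If the set is not empty, they form an integral of renormalized amplitudes of smaller graphs against Schwartz functions, which is finite by induction. So the remaining term, in which all $\alpha_e\leq1$, is finite with the same counterterms. It is entire in $m^2$, and we may put $m=0$. This removes the mass counterterms.

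We absorb the factor $(4\pi)^{-D/2}$ of each loop into the coupling, and we write $W=\Psi_G^{-D/2}=\Psi_G^{\epsilon-2}$. With (\ref{propagator}), a vertex graph at zero momentum and the coefficient of $-p^2$ in a self-energy graph with momentum $p$ are, respectively,
$$
\Phi(G)=\int_{[0,1]^N}W\,\dd\alpha\qquad\text{and}\qquad\Phi(G)=\int_{[0,1]^N}R\,W\,\dd\alpha .
$$
Here $R$ is the effective resistance between the two vertices with legs. The product $R\Psi_G$ is a polynomial, so these are cube integrals with $\psi=\Psi_G$. The counterterms are given by Bogoliubov's recursion
\begin{equation}\label{bogoliubov}
Z_G=-K\Big[\Phi(G)+\sum_\gamma Z_{\gamma_1}\cdots Z_{\gamma_t}\,\Phi(G/\gamma)\Big].
\end{equation}
The operator $K$ takes the polar part. The sum is over the non-empty sets $\gamma=\{\gamma_1,\ldots,\gamma_t\}$ of vertex-disjoint proper subgraphs which are vertex or self-energy graphs. A contracted self-energy graph leaves a 2-valent vertex with the factor $-k^2$. In $\Phi(G/\gamma)$ this factor acts on the integrand as the derivative $\partial_e$ for an adjacent edge $e$.

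Let $z_G$ be the coefficient of $1/\epsilon$ in $Z_G$. We use the following standard formulae (see \cite{KSF,KP}). First,
\begin{equation}\label{betasum}
\beta_\ell=(-1)^\ell\,2\ell\sum_{G\ {\rm vertex}}\kappa_G\,z_G+\sum_{G\ \text{self-energy}}\kappa'_G\,z_G ,
\end{equation}
where the sums are over graphs with $\ell$ loops and the coefficients are rational. The number $\kappa_G$ is a positive multiple of the sum of $n^{\#\text{closed paths}}$ over all ways to pair the half-edges at each vertex. By Euler's theorem one of these pairings has no closed path. So $\kappa_G>0$ for $n\geq0$. Second, $\mu_\ell$ is a rational combination of the $z_G$ of self-energy graphs and of vertex graphs with a 2-valent vertex (the mass insertion), all with $\ell$ loops. Finally, $\beta_1=(n+8)/3$ and $\mu_1=-(n+2)/3$.

\begin{defn}\label{deflift}
We define $Z_G^\mm$ by (\ref{bogoliubov}) with every cube integral replaced by its lift. The formulae above and (\ref{exponents}) then define $z_G^\mm$, $\beta_\ell^\mm$, $\mu_\ell^\mm$, $\nu_\ell^\mm$, $\omega_\ell^\mm$ in $\sP$.
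\end{defn}

By Example \ref{exbubble} we have $\beta_1^\mm=\beta_1$ and $\mu_1^\mm=\mu_1$, so that (\ref{exponents}) can be solved in $\sP[[\epsilon]]$.

For a primitive graph the sum in (\ref{bogoliubov}) is empty. Euler's identity $\sum_e\partial_e(\alpha_eW)=\ell\epsilon W$ shows that $\ell\epsilon\,\Phi^\mm(G)$ is the sum of the lifted integrals of $W$ over the facets $\alpha_e=1$. These facets subdivide the projective domain of (\ref{period}). By Lemma \ref{lemstokes} (2),
\begin{equation}\label{primitivepole}
\Phi^\mm(G)=\frac{P^\mm(G)}{\ell\epsilon}+O(\epsilon^0),\qquad z_G^\mm=-\frac{P^\mm(G)}{\ell},
\end{equation}
where $P^\mm(G)$ is the motivic period of (\ref{period}), as in \cite{BEK,Bcosmic}.

\begin{thm}\label{thmct}
Let $G$ be a vertex graph or a self-energy graph with $\ell\geq2$ loops. Then $\hgt z_G^\mm\leq2\ell-3$. Suppose that $\ell\geq3$. If $G$ is primitive with $T_G\neq0$, then $z_G^\mm\in\sP_{T_G,\,2\ell-3}$. In all other cases $\hgt z^\mm_G\leq2\ell-4$.
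\end{thm}

The proof is in Section \ref{sectpf}.

\section{Initial integrations}\label{sectini}
In four dimensions the first three integrations of a period produce only one logarithm \cite{Bper}. In this section we establish a version of this fact in $D$ dimensions. Every step is an instance of Stokes' formula, so it holds for the lifts.

At a 3-valent vertex we use the notation of (\ref{star}), with $(i,j,k)$ a cyclic permutation of $(1,2,3)$. On the unit cube we have $0\leq b_i\leq N$, because an effective resistance is at most the sum of all resistances. Moreover, $\partial_j\Psi_G=f_0(s_i+s_k)$ and $E\leq(s_j+s_k)(s_i+s_k)$. Hence $\Psi_G$ is bounded by constant multiples of $f_0$ and of $\partial_j\Psi_G$, and both are admissible denominators. Since $W$ is homogeneous of degree $-D$ in $s_1,s_2,s_3$, and since $\Psi_G$ is linear in $\alpha_j$,
\begin{equation}\label{twosteps}
W=\frac1{2\epsilon-1}\sum_{i=1}^3\partial_i(s_iW),\qquad W=\frac1{\epsilon-1}\,\partial_j\Big(\frac{\Psi_G^{\epsilon-1}}{\partial_j\Psi_G}\Big).
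\end{equation}

\begin{lem}\label{lemstar}
Let $G$ be a vertex graph with a 3-valent vertex. Then $(1-\epsilon)(1-2\epsilon)\Phi^\mm(G)$ is a signed sum of lifts of cube integrals of dimension $N-2$. If $\ell\geq3$, each of their forms $\theta$ has $T(\theta)=T_G$.
\end{lem}
\begin{proof}
We integrate $\alpha_i$ with the first identity in (\ref{twosteps}) and then $\alpha_j$ with the second one. This gives
$$
(1-\epsilon)(1-2\epsilon)\Phi(G)=\sum_{i=1}^3\ \sum_{a,a'\in\{0,1\}}(-1)^{a+a'}\int\frac{s_i\Psi_G^{\epsilon-1}}{\partial_j\Psi_G}\bigg|_{\alpha_i=a,\ \alpha_j=a'}\dd\alpha_k\,\dd\alpha' .
$$
Consider one term, in which $s_i=a+b_i$ and $s_j=a'+b_j$. If $s_i$ vanishes identically, then so do $\theta$, $f_i$ and $T_G$. Otherwise put $u=s_i+s_k$. Then $E=u(s_i+s_j)-s_i^2$, so $E/u$ can replace $\alpha_k$ as a birational coordinate. We obtain
$$
\theta=\frac{s_i\,\dd u\,\dd\alpha'}{f_0^2\,uE}=\dlog\frac Eu\wedge\frac{\dd\alpha'}{f_0(af_0+f_i)} .
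$$
There are $2\ell-3$ variables $\alpha'$. The degrees of $f_0$ and $f_i$ are $\ell-2$ and $\ell-1$. Substitute $\alpha'=\lambda y$, with one coordinate of $y$ equal to 1. Then
$$
\frac{\dd\alpha'}{f_0(af_0+f_i)}=\pm\frac{\dd\lambda\,\dd y}{f_0(y)\,(af_0(y)+\lambda f_i(y))} .
$$
If $f_i=0$, this form is exact and $T_G=0$. Otherwise it equals
$$
\pm\dlog\big(af_0(y)+\lambda f_i(y)\big)\wedge\frac{\dd y}{f_0(y)f_i(y)} .
$$
The claim follows from (\ref{star}) and Lemma \ref{lemforms}.
\end{proof}

\begin{lem}\label{lemseries}
Let $G$ be a vertex graph with no 3-valent vertex. If $\ell\geq2$, then $\hgt\Phi^\mm(G)\leq N-2$. If $\ell\geq3$, then $\hgt\Phi^\mm(G)\leq N-3$.
\end{lem}
\begin{proof}
The graph has two 2-valent vertices. Because it is not the bubble, they share at most one edge. If $W$ depends on $\alpha_1,\alpha_2$ only through their sum, then
$$
\rho'(\alpha_1)W=(\partial_1-\partial_2)\big(\rho(\alpha_1)W\big)
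$$
for every polynomial $\rho$. We use this once at each of the two vertices. It writes $\Phi(G)$ as a sum of cube integrals of dimension $N-2$, which gives the first bound. Depending on whether or not the vertices share an edge, the forms are
\begin{equation}\label{seriesforms}
\frac{\rho(u)\,\dd u\,\dd\alpha'}{\psi^2}\qquad\text{or}\qquad\frac{\rho_1(u_1)\rho_2(u_2)\,\dd u_1\dd u_2\,\dd\alpha'}{\psi^2} .
\end{equation}
Here $\deg\rho\leq2$, $\deg\rho_1,\deg\rho_2\leq1$, and $\psi$ has degree $\leq1$ in each variable. For $\ell\geq3$ there is at least one variable $\alpha'$. We show that the forms are then exact, so that Lemma \ref{lemheight} (2) gives the second bound.

In the first form write $\psi=A_1u+A_0$. If $A_1=0$, the form is a polynomial in $u$ and hence exact. Otherwise, up to a derivative in $u$ of a rational function, it is
$$
\dlog\psi\wedge\frac{\rho'(-A_0/A_1)}{A_1^2}\,\dd\alpha' .
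$$
The last fraction is a linear combination of $1/A_1^2$ and $A_0/A_1^3$. Both have a rational primitive in any of the variables $\alpha'$, because $A_0$ and $A_1$ have degree $\leq1$ in it. So the first form is exact. The same step with the variable $u_1$ shows that the second form in (\ref{seriesforms}) is exact, or equals, up to an exact form, the product of $\dlog\psi$ with a form of the first kind.
\end{proof}

\begin{lem}\label{lemself}
If $G$ is a self-energy graph, then $\hgt\Phi^\mm(G)\leq N-2$.
\end{lem}
\begin{proof}
If both legs are at the same vertex, then $R=0$. Otherwise they are at two 3-valent vertices $v$ and $v'$, and we use (\ref{star}) at $v$. Let $R_i$ be the effective resistance of $H=G-v$ between $v_i$ and $v'$, and set $y_i=(b_i-R_i)/2$. The products $f_0y_i$ are polynomials in $\alpha'$.

Send a unit current from $v$ to $v'$, with the part $J_i$ in the edge $i$. The minimal energy in $H$ is
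$$
\sum_iJ_iR_i-\sum_{i<j}J_iJ_j(b_i+b_j)=\sum_i(b_iJ_i^2-2y_iJ_i).
$$
So $R$ is the minimum of $\sum_i(s_iJ_i^2-2y_iJ_i)$ subject to $J_1+J_2+J_3=1$. This minimum is
\begin{equation}\label{resistance}
R=\frac1E\Big(s_1s_2s_3-2\sum_iy_is_js_k-\sum_i(y_j-y_k)^2s_i\Big).
\end{equation}
Let $\Lambda$ be the ring generated by $\alpha'$, $1/f_0$ and the elements of $\QQ(\epsilon)$ which are regular at 0. Let $\sD$ be the $\Lambda$-module of all sums $\sum_{i=1}^3\partial_i(\rho_iW)$ with $\rho_i\in\Lambda[\alpha_i]$. The lifted integral of an element of $\sD$ has height $\leq N-2$, because we can integrate $\alpha_i$ and then, by (\ref{twosteps}), $\alpha_j$.

We have $W\in\sD$ by (\ref{twosteps}). Differentiation gives
\begin{align*}
\frac{s_j+s_k}E\,W&=-\frac2D\,\partial_iW,\\
\frac{s_js_k}E\,W&=\Big(1-\frac2D\Big)W+\frac2D\,\partial_i(s_iW),\\
\frac{s_1s_2s_3}E\,W&=\frac2D\,\partial_1(s_1^2W)-\frac{2\epsilon}D\,s_1W .
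\end{align*}
With (\ref{resistance}) we find $RW\equiv-(2\epsilon/D)s_1W$ modulo $\sD$. In $s_1W$ we can integrate $\alpha_2$ by (\ref{twosteps}), which gives height $\leq N-1$. The factor $\epsilon$ lowers the height by one.
\end{proof}

\section{Proof of Theorems \ref{thmct} and \ref{main}}\label{sectpf}
\begin{proof}[Proof of Theorem \ref{thmct}]
We say that a series which belongs to a graph with $N$ edges \emph{saves} $s$ if it has height $\leq N-s$. In each product in (\ref{bogoliubov}) the numbers of edges add up to the number of edges of $G$. So the savings of the factors add. We collect what we know about the integrals.
\begin{enumerate}
\item[(a)] Every $\Phi^\mm(G)$ saves 2, except for the bubble, which saves 1. This follows from Example \ref{exbubble} and Lemmas \ref{lemheight}, \ref{lemstar}, \ref{lemseries}, \ref{lemself}.
\item[(b)] Every $\Phi^\mm(G/\gamma)$ saves 1. If $\gamma$ contains a self-energy graph, the integrand is a derivative and we apply Stokes' formula. Otherwise we use (a).
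\item[(c)] If $G$ is a vertex graph with $\ell\geq3$ and $T_G=0$, then $\Phi^\mm(G)$ saves 3. This follows from Lemmas \ref{lemheight} (2), \ref{lemstar} and \ref{lemseries}.
\end{enumerate}
By (a), (b) and induction on the number of edges, every $Z^\mm_G$ saves 1. Hence every product in (\ref{bogoliubov}) saves 2, and $Z_G^\mm$ saves 2 unless $G$ is the bubble. For $\ell\geq2$ we get $\hgt z_G^\mm\leq N-3$. This is $2\ell-3$ for a vertex graph and $2\ell-4$ for a self-energy graph.

Let $G$ be a vertex graph with $\ell\geq3$. We claim that every product in (\ref{bogoliubov}) saves 3. If $t\geq2$, or if $t=1$ and $\gamma_1$ is not a bubble, the counterterms save 2 and we use (b). If $\gamma$ is a single bubble, then $G/\gamma$ is a vertex graph with at least two loops and we use (a). This proves the claim. If $T_G=0$, then $Z_G^\mm$ saves 3 by (c), and $\hgt z_G^\mm\leq2\ell-4$. By Lemma \ref{lemsub} this covers all graphs which are not primitive.

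Finally, let $G$ be primitive with $T_G\neq0$. It has no 2-valent vertex, because deleting that vertex would leave a subgraph with $2\ell-2$ edges and $\ell-1$ loops. So it has a 3-valent vertex. By (\ref{primitivepole}), $-z_G^\mm$ is the coefficient of $1/\epsilon$ in $(1-\epsilon)(1-2\epsilon)\Phi^\mm(G)$. By Lemmas \ref{lemstar} and \ref{lemheight} (3) it lies in $\sP_{T_G,N-3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We write $\equiv$ for equality up to periods of height $\leq2\ell-4$. For a geometry $T$ let $\xi_T$ be the partial sum in the statement of the theorem. By (\ref{betasum}), (\ref{primitivepole}) and Theorem \ref{thmct},
\begin{equation}\label{betatop}
\beta_\ell^\mm\equiv2(-1)^{\ell+1}\sum_T\xi_T,\qquad\xi_T\in\sP_{T,\,2\ell-3},\qquad\mu_\ell^\mm\equiv0 .
\end{equation}
The last statement holds because no primitive graph contributes to $\mu_\ell$.

The fixed point solves $2\epsilon=\sum_k\beta_kg_*^k$, so that $g_*=g_1\epsilon+\ldots$ with $g_1=2/\beta_1$. Give $\beta_k$ and $\mu_k$ the degree $k-1$. Then $\nu_\ell$ and $\omega_\ell$ are polynomials over $\QQ$ of degree $\leq\ell-1$ in the $\beta_k$ and $\mu_k$ with $k\geq2$. By Theorem \ref{thmct} each of these variables has height $\leq2(k-1)-1$. So a monomial of degree $e$ with $t$ factors has height $\leq2e-t$. Only the monomials $\beta_\ell$ and $\mu_\ell$ can exceed $2\ell-4$. The coefficient of $\beta_\ell\,\epsilon^\ell$ in $g_*$ is $-g_1^\ell/\beta_1$, and $\omega=2\epsilon+\sum_k(k-1)\beta_kg_*^k$. With $\mu_\ell^\mm\equiv0$ we obtain
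\begin{equation}\label{exponenttop}
\nu_\ell^\mm\equiv\frac{\mu_1g_1^\ell}{4\beta_1}\,\beta_\ell^\mm,\qquad\omega_\ell^\mm\equiv(\ell-1)\,g_1^\ell\,\beta_\ell^\mm .
\end{equation}
Both factors are non-zero rational numbers.

If $T$ is the geometry of a primitive $\phi^4$ graph with $\ell$ loops, then $\per\xi_T=\sum\kappa_GP(G)>0$. Hence $\xi_T\neq0$. Now Lemma \ref{lemsep} with $k=2\ell-3$ gives the statements on constituents and conjugates. The height $2\ell-3$ is attained because graphs with $T_G\neq0$ exist for every $\ell\geq3$, see Lemma \ref{lemfamily} below.
\end{proof}

\begin{ex}
For $n=1$ the graph $K_4$ has $\kappa_G=1$ and period $6\zeta(3)$. Equations (\ref{betatop}) and (\ref{exponenttop}) give the terms $12\zeta(3)$ in $\beta_3$, $-8\zeta(3)/27$ in $\nu_3$, and $64\zeta(3)/9$ in $\omega_3$. These are the known values \cite{KSF}.
\end{ex}

\section{Geometries of large dimension}\label{sectprod}
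To prove Theorem \ref{nontate} we need one suitable graph at each loop order. We construct it by joining copies of the K3 graph of \cite{K3}.

Let $G$ and $G'$ be primitive $\phi^4$ graphs with $\ell,\ell'\geq3$ loops. Suppose that $v$ is a 3-valent vertex of $G$ whose neighbor $v_1$ is also 3-valent, and likewise for $v'$ and $v_1'$ in $G'$. The \emph{join} $G*G'$ is obtained from $H=G-v$ and $H'=G'-v'$ by identifying $v_1$ with $v_1'$ and adding the two edges $v_2v_2'$ and $v_3v_3'$, which we label 2 and 3. It is a $\phi^4$ graph with $\ell+\ell'-2$ loops and twice as many edges. For $G'=K_4$ the join undoes a double triangle reduction \cite{BY} of the completed graph.

\begin{lem}\label{lemjoin}
The graph $G*G'$ is primitive. If $T_G$ and $T_{G'}$ are non-zero of weights $w$ and $w'$, then $T_{G*G'}$ is non-zero of weight $w+w'$.
\end{lem}
\begin{proof}
For a non-empty set $S$ of vertices which spans $e(S)$ edges let $\delta(S)=2|S|-2-e(S)$. A connected graph without self-loops and with $N=2\ell$ is primitive if and only if $\delta(S)>0$ for all proper subsets with $|S|\geq2$. Let $S$ be such a subset in $G*G'$. We may assume that its parts $S_1$ in $H$ and $S_2$ in $H'$ are not empty. Suppose that $S$ spans $k$ of the edges $2,3$.

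If $v_1\notin S$, then $\delta(S)=\delta(S_1)+\delta(S_2)+2-k$. This is positive, because $k=2$ forces $|S_1|\geq2$. If $v_1\in S$, then $\delta(S)=\delta(S_1)+\delta(S_2)-k$. By symmetry we may assume that $S_1$ is not all of $H$. It contains at least $k+1$ neighbors of $v$, so $\delta(S_1\cup\{v\})\geq1$ in $G$ gives $\delta(S_1)\geq k$. Hence $\delta(S)\geq\delta(S_2)$. This is positive unless $S_2=\{v_1\}$, and in that case $\delta(S)=\delta(S_1)>0$.

We mark the quantities (\ref{star}) of $G'$ with a prime. A graph polynomial is the determinant of the energy form on the lattice of cycles. Eliminating the cycles of $H$ and of $H'$ gives the factor $f_0f_0'$ and replaces both networks by their stars. So
$$
\Psi_{G*G'}=f_0f_0'\,(t_1t_2+t_1t_3+t_2t_3),
$$
where $t_1=b_1+b_1'$ and $t_i=b_i+b_i'+\alpha_i$ for $i=2,3$. By (\ref{dodgson}) we get $\Psi^{2,3}_{G*G'}=\pm f_0f_0't_1=\pm(f_1f_0'+f_0f_1')$. Choose an edge $e$ of $H$, and write $f_1=A_1\alpha_e+A_0$ and $f_0=B_1\alpha_e+B_0$. The 3-invariant of the edges $2,3,e$ is
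$$
f=(A_1f_0'+B_1f_1')(A_0f_0'+B_0f_1').
$$
Write the variables of $H'$ as $\lambda y$, with one coordinate of $y$ equal to 1. The Jacobian $\lambda^{2\ell'-4}$ cancels against a factor of $f$, and two factors remain which are linear in $\lambda$. As in (\ref{resultant}), there is a birational coordinate $t$ in place of $\lambda$ such that
$$
\frac{\dd\alpha}f=\pm\dlog t\wedge\frac{\dd y}{f_0'(y)f_1'(y)}\wedge\frac{\prod_{a\in H\setminus e}\dd\alpha_a}{A_1B_0-A_0B_1} .
$$
By (\ref{star}) and Lemma \ref{lemforms} (2), (3), the two denominators are non-zero and the last two forms have the geometries $T_{G'}$ and $T_G$. We conclude with Lemma \ref{lemforms} (1).
\end{proof}

The eight loop graph in Section 6 of \cite{K3} has the vertices $1,\ldots,9$ and the edges
$$
34,\ 14,\ 13,\ 12,\ 27,\ 25,\ 58,\ 78,\ 89,\ 59,\ 49,\ 47,\ 35,\ 36,\ 67,\ 69 .
$$
By Theorem 7 in \cite{K3} its $c_2^{(p)}$ is $-a_p^2$ modulo $p$, where $a_p$ is the trace of Frobenius of the elliptic curve $y^2+xy=x^3-x^2-2x-1$. This curve has complex multiplication by $\QQ(\sqrt{-7})$. We complete the graph to a 4-regular graph with a vertex $0$ adjacent to $1,2,6,8$, and then we delete the vertex $1$. The result $G_8$ is primitive \cite{Scensus}. Its 3-valent vertices form the two adjacent pairs $\{0,2\}$ and $\{3,4\}$. E. Panzer and Yeats \cite{PY} proved that at primes the $c_2$ does not depend on the vertex which is deleted from a 4-regular graph. So $c_2^{(p)}(G_8)\equiv-a_p^2\mod p$.

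\begin{lem}\label{lemfamily}
For every $\ell\geq3$ there is a primitive $\phi^4$ graph $G$ with $\ell$ loops such that $T_G$ is non-zero of weight $\geq2\lfloor(\ell-2)/6\rfloor$.
\end{lem}
\begin{proof}
Suppose that $T_{G_8}$ is zero or has weight $\leq1$. By Lemma \ref{lemc2} and $\dim\gr_F^0\leq1$, it is then zero, a character of order $\leq2$, or $H^1$ of an elliptic curve over $\QQ$. In each case its Frobenius trace is an integer of absolute value $\leq2\sqrt p$. By (\ref{c2trace}) this integer is congruent to $a_p^2$ modulo $p$ for almost all $p$. But Hecke's equidistribution theorem gives infinitely many primes with $p/3<a_p^2<2p/3$. This is a contradiction for $p>36$. So $T_{G_8}$ is non-zero of weight $\geq2$.

In both $K_4$ and $G_8$ the four 3-valent vertices form two adjacent pairs. The join of two graphs with this property uses one pair of each graph and keeps the other one. So it has the property again, and we can iterate. Write $\ell-2=6m+j$ with $0\leq j\leq5$, and join $m$ copies of $G_8$ and $j$ copies of $K_4$. The number $\ell-2$ is additive under joins, so the result has $\ell$ loops. The claim follows from Example \ref{exK4} and Lemma \ref{lemjoin}.
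\end{proof}

\begin{proof}[Proof of Theorem \ref{nontate} and Corollary \ref{numbers}]
Take $G$ from Lemma \ref{lemfamily}, and let $w$ be the weight of $T_G$. By Theorem \ref{main}, $T_G^\vee(3-2\ell)$ is a constituent of $M(\xi)$. It has a Hodge component of type $(2\ell-3,2\ell-3-w)$, and $w\geq2$ for $\ell\geq8$. A motive which is mixed Tate over a number field has only Hodge types $(k,k)$. This proves the theorem.

A number as in the corollary is the period of a matrix coefficient $\xi'$ of a motive with only Hodge types $(k,k)$. If $\per\xi=\per\xi'$, the period conjecture gives $\xi=\xi'$. Then $M(\xi)$ is a subquotient of that motive, which is impossible.
\end{proof}

\section{Problems}
By Theorem \ref{main}, the search for a description of the $\phi^4$ geometries, which is the main problem of \cite{Sgeo}, can be phrased without graphs. It asks for the constituents of top height in the coefficients of $\nu$. We close with three questions that our proof leaves open.

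The exponent $\eta$ is not covered. Its coefficient of $\epsilon^{\ell+1}$ contains $\beta_\ell$, but it also contains self-energy graphs with $\ell+1$ loops, and our bound for these is too weak by two.

\begin{problem}
Show that $\hgt z_G^\mm\leq2\ell-6$ for self-energy graphs with $\ell\geq3$ loops. This would extend Theorem \ref{main} to $\eta$.
\end{problem}

The $c_2$ accounts for the top height only. Below it, graphs with subdivergences contribute, and we have no positivity.

\begin{problem}
Describe the constituents of $M(\nu_\ell^\mm)$ of height $2\ell-4$.
\end{problem}

Finally, the proof uses that the integrands and the factors $\kappa_G$ are positive. This fails in theories with fermions or gauge fields.

\begin{problem}
Decide whether the motivic $\beta$-function of quantum electrodynamics is mixed Tate at all loop orders.
\end{problem}

\end{document}
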